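\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{ques}[prop]{Question}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Negative intermediate Ricci curvature]{Existence of complete metrics of negative fourth intermediate Ricci curvature on all manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C20, 53C21}
\keywords{Intermediate Ricci curvature, hyperbolic manifolds, surgery}

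\begin{abstract}
We prove that every smooth manifold of dimension $n\geq5$ carries a complete metric with $\Ric_4<0$. Thus negative $k$-th intermediate Ricci curvature has no topological obstruction for any $4\leq k\leq n-1$, the case $k=n-1$ being Lohkamp's theorem. On the interior of a compact manifold with boundary the metric can be taken conformally compact, with any conformal infinity. We end with some comments on the cases $k=2,3$, which we do not settle.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a Riemannian manifold and let $1\leq k\leq n-1$. One writes $\Ric_k<0$ if $\sum_{i=1}^k\sec(e_0,e_i)<0$ for all orthonormal vectors $e_0,\dots,e_k$. This condition weakens as $k$ increases. It means negative sectional curvature for $k=1$ and negative Ricci curvature for $k=n-1$.

\begin{ques}\label{q}
For which $k$ does every closed $n$-manifold admit a metric with $\Ric_k<0$?
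\end{ques}

The two extreme cases have opposite answers. For $k=1$ the Cartan--Hadamard theorem forces $M$ to be aspherical. For $k=n-1\geq2$ there is no restriction at all, by the theorem of Lohkamp \cite{Lo}, which followed the three-dimensional work of Gao--Yau \cite{GY} and Brooks \cite{Br}. We know of no published existence theorem covering all closed manifolds for any $k\leq n-2$. Our first theorem answers Question \ref{q} for all but two values of $k$.

\begin{thm}\label{main}
Every smooth manifold without boundary of dimension $n\geq5$ admits a complete metric with $\Ric_4<0$. This metric has $\Ric_k<0$ for all $4\leq k\leq n-1$.
\end{thm}

The point is that the bound on $k$ does not depend on the dimension. For instance, a sphere of any dimension carries a metric whose Jacobi operators each have at most three nonnegative eigenvalues. Also, every tangent $5$-plane has negative scalar curvature. Hence the $p$-curvatures are negative for $p\leq n-5$; the extension of Lohkamp's theorem to these curvatures was proposed by Labbi \cite{La}.

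We also obtain a result for manifolds with boundary. Here complete metrics of negative Ricci curvature exist in every conformal class, by Gursky--Streets--Warren \cite{GSW}. Wang--Zhu \cite{WZ} prescribe the conformal infinity under negative sectional curvature, on a topologically restricted class of manifolds.

\begin{thm}\label{bdry}
Let $M^n$, $n\geq5$, be a compact connected manifold with nonempty boundary, and let $\gamma$ be a metric on $\del M$. Then the interior of $M$ admits a complete metric with $\Ric_4<0$ which equals $dr^2+e^{2r}\gamma$ outside a compact set.
\end{thm}

The proof is an induction on dimension. The lower-dimensional cases allow us to attach handles of index less than $n$ to a convex boundary. The difficulty is the last handle, since the boundary grows with each attachment. To overcome it we construct a metric on $X\times D^2$, with $X^{n-2}$ hyperbolic, which contains a hyperbolic region much larger than its convex boundary. We embed $X\times D^2$ in $S^n$, extend the metric across the complement minus a long thin ball, and fit the resulting boundary into a hole drilled in the hyperbolic region. This closes the manifold up to $S^1\times S^{n-1}$, and one surgery gives $S^n$.

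Several ingredients have precedents. Attaching $1$-handles at conformal infinity appears in \cite{MP,WZ}. Hyperbolic manifolds with orthogonal walls, and metrics in which they smooth cube complexes, come from the hyperbolization of Charney--Davis \cite{CD} and Ontaneda \cite{On}. We repeatedly take a large exponent in a function so that its Hessian dominates the background curvature, as is done for the barriers in \cite[\S3]{GSW}. The embedding argument adapts Browder's method \cite{B1}.

The paper is arranged as follows. Section 2 sets up the induction and proves an extension result for cobordisms. Section 3 produces the manifold $X$, and Section 4 the model metric. Section 5 contains the proofs of the two theorems, and Section 6 discusses the remaining values of $k$.

\section{Setup for Theorem \ref{main}}

Let $\N$ denote minus the curvature operator, as a quadratic form on $\Lambda^2TM$, so that hyperbolic space has $\N=I$. For symmetric forms $A,B$ let $A\wedge B$ be half their Kulkarni--Nomizu product, so that $g\wedge g=I$. We write $|A'|\leq A$ for $-A\leq A'\leq A$. If also $|B'|\leq B$, then $|A'\wedge B'|\leq A\wedge B$. For $1$-forms we put $a\odot b=\frac12(a\otimes b+b\otimes a)$.

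\begin{defn}
A form $\N$ is \emph{admissible} if $\sum_{i=1}^4\N(e_0\wedge e_i)>0$ for all orthonormal $e_0,\dots,e_4$. A metric is admissible if its form $\N$ is.
\end{defn}

This condition is open and convex. It is preserved by adding nonnegative forms and by restricting to subspaces, and it is empty in dimensions at most four.

\begin{lemma}\label{alg}
Let $V\subset V'$, and let $\N$ be an admissible form on $\Lambda^2V$ which is at least $-\sigma\leq0$ on unit simple bivectors. If $\beta>3\sigma$, then $\N\oplus\beta I$ is admissible on $\Lambda^2V'=\Lambda^2V\oplus(\Lambda^2V)^\perp$.
\begin{proof}
Write $e_0=\cos\omega\,e+\sin\omega\,e'$ with unit vectors $e\in V$ and $e'\perp V$. Let $\mu_i$ be the eigenvalues of $y\mapsto\N(e\wedge y)$ on $V\cap e^\perp$. The corresponding form for $e_0$ has the eigenvalues $\mu_i\cos^2\omega+\beta\sin^2\omega$, and all its others equal $\beta$. Four eigenvalues of the first kind have positive sum. Any other four have sum at least $\beta-3\sigma$.
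\end{proof}
\end{lemma}

In particular, if $(Y,g_Y)$ is admissible and $\sec<\frac13$, then
\begin{equation}\label{cosh}
g_{\mathbb H^q}+\cosh^2\!\rho\;g_Y\quad\text{is admissible,}
\end{equation}
where $\rho$ is the distance from a point of $\mathbb H^q$. Indeed its curvature is $\tanh^2\!\rho\,I+\cosh^{-2}\!\rho\,(\N_Y\oplus I)$.

We call $\F(\gamma)=dr^2+e^{2r}\gamma$ the \emph{funnel} over $\gamma$. It has $\N=I+O(e^{-2r})$. The following three modifications will be used often.
\begin{itemize}
\item Far out, a funnel over $\gamma$ can be changed into one over any $\gamma'$ by slow linear interpolation. This keeps $\N$ close to $I$ and changes nothing where $\gamma=\gamma'$.
\item A conformally compact metric $x^{-2}(dx^2+\gamma+O(x))$ becomes a funnel, with $r=-\log x$, if the error is cut off at small $x$. Again $\N$ stays close to $I$.
\item Warping functions with $1$-jets $(a_0,a_1)$ and $(b_0,b_1)$ can be joined by a strictly convex function on an interval of length $\ell$ whenever $\ell a_1<b_0-a_0<\ell b_1$.
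\end{itemize}

We will prove the following statement by induction on $j$. It is trivial for $j\leq4$.
\[
(\star_j)\qquad
\begin{array}{l}
\text{For every $R$ the standard sphere $S^j$ has an admissible metric}\\
\text{containing an isometric copy of the ball $B_R\subset\mathbb H^j$.}
\end{array}
\]
Such a metric can also be chosen with $\sec<\frac13$. To see this, start with $B_{R+2}$ and scale up by a large factor. Then replace the scaled ball by $dr^2+f^2d\omega^2$, with $f$ convex and $f=\sinh r$ for $r\leq R$. Note also that the complement of the ball is a standard disk, by the disk theorem.

\begin{lemma}\label{handle}
Assume $(\star_j)$, where $1\leq j<n$. Let $g$ be admissible with end $\F(\gamma)$, $r\geq r_0$. Suppose an open set $O$ of the boundary at infinity is isometric to the $\frac12$-neighborhood of the unit sphere of $\R^j\subset\R^{n-1}$. Then the manifold obtained by attaching a $j$-handle along this sphere has an admissible metric with end $\F(\gamma')$, $r\geq r_1$. The metric is changed only over $O$ and for $r>r_0+1$, and the change depends only on $r_0,j,n$.
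\begin{proof}
Over $O$ the funnel is part of the upper half-space, with height $x=e^{-r}$. The unit sphere bounds a hemisphere $\mathbb H^j$, and $\mathbb H^n=\mathbb H^{n-j}\times_{\cosh\rho}\mathbb H^j$. The part over $\mathbb H^j\setminus B_R$ lies within Euclidean distance $O(e^{-R})$ of the unit sphere. For large $R$, replace this part by $\mathbb H^{n-j}\times_{\cosh\rho}(S^j\setminus B_R)$, where $S^j$ contains $B_{R+1}$ and has $\sec<\frac13$. This attaches the handle, and the metric is admissible by \eqref{cosh}.

On the overlap, $x\cosh\rho$ is smooth and positive up to infinity, because $1/x$ is a linear function on the hyperboloid. Extend it positively over the handle. Then $x$ is a defining function, and in the coordinates given by its gradient flow the metric is $x^{-2}(dx^2+\gamma'+O(x))$. Cut off the error.
\end{proof}
\end{lemma}

We need to attach many handles at a bounded cost.

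\begin{defn}
Consider compact Riemannian $n$-manifolds $Z$ with $\del Z=Y_-\sqcup Y_+$ and boundary metrics $\gamma_\pm$. A family of these is \emph{tame} if the following hold uniformly: the metric is a product on a collar of the boundary, the double has injectivity radius bounded below, the curvature and its first ten derivatives are bounded, and $\dist(\cdot,Y_+)$ is bounded. A \emph{column} is an isometric product $O\times[0,1]\subset Z$ running from an open set $O\subset Y_-$ to $Y_+$. Let $O'$ be the set of points of $O$ at distance at least $1$ from $\del O$.
\end{defn}

\begin{prop}\label{ext}
Assume $(\star_j)$ for all $j<n$. Given a tame family and a sufficiently large $R_-$, there is $R_+$ such that every member $Z$ has an admissible metric which is $\F(\gamma_-)$, $r\geq R_-$, near $Y_-$ and is $\F(\gamma_+)$, $r\leq R_+$, near $Y_+$. If a column is given, $O'\times[0,1]$ can be taken to be the part $O'\times[R_-,R_+]$ of the funnel.
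\begin{proof}
All bounds in this proof are uniform over the family. We first construct a Morse function without local maxima. Let $w_0$ be harmonic, equal to $0$ on $Y_-$ and to $1$ on $Y_+$, and let $\Delta w_1=1$ with zero boundary values. Since $\dist(\cdot,Y_+)$ is bounded, elliptic estimates bound both functions and their derivatives. The Harnack inequality and the Hopf lemma give $w_0\geq c\min(1,\dist(\cdot,Y_-))$ and $-w_1\geq c\dist(\cdot,\del Z)$. So for a small fixed $\epsilon$ the function $w=w_0+\epsilon w_1$ maps the interior to $(0,1)$, has gradient bounded below near $\del Z$, and satisfies $\Delta w=\epsilon$.

If there is a column, we first stretch the metric horizontally by a large fixed factor over the $\frac23$-neighborhood of $O'$. A bounded harmonic function vanishing on both faces of a wide slab is exponentially small in its middle. Hence, for small $\epsilon$, $w$ is $C^1$-close to the height function over the $\frac12$-neighborhood of $O'$. A horizontal cutoff makes it equal to the height near $O'\times[0,1]$ without creating critical points.

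Cover the rest of the interior by coordinate balls of fixed size, divided into boundedly many families of disjoint balls. For each family in turn, add cut-off linear functions, much smaller than those added before. By Sard's theorem and compactness of the local data, this makes all critical points uniformly nondegenerate, and so uniformly separated. None is a maximum, since $\Delta w>0$ there. Adding small constants near the critical points, we put all critical values in a fixed finite set.

The gradient flow now builds $Z$ from $Y_-\times[0,1]$ in boundedly many layers of disjoint handles of index less than $n$. The attaching maps are uniformly bounded and miss $O'$. For each layer, interpolate the funnel to one whose boundary metric is the model of Lemma \ref{handle} on the attaching regions, and apply that lemma. A $0$-handle is a new copy of $\mathbb H^n$. Finally interpolate to $\gamma_+$. Each step increases $r$ by a bounded amount and changes nothing over $O'$.
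\end{proof}
\end{prop}

\section{Construction of the Hyperbolic Manifold}

From now on $m=n-2\geq3$. The purpose of this section is the following auxiliary fact.

\begin{prop}\label{X}
There is a closed connected hyperbolic manifold $X^m$ such that $X\times D^2$ embeds smoothly in $S^n$, and $X$ contains totally geodesic hypersurfaces $X_1,\dots,X_m$, possibly disconnected, with the following properties. Each $X_j$ divides $X$ into a positive and a negative part. The $X_j$ meet orthogonally, and they have a point in common.
\end{prop}

A subgroup is a \emph{virtual retract} if it is a retract of a subgroup of finite index. Let $\Gamma$ be a virtual retract of a right-angled Artin group. Then its subgroups of finite index are also virtual retracts. Moreover $\Gamma$ is good in the sense of Serre \cite[Proposition 3.8]{MZ}, so every class of positive degree in $H^*(\Gamma;\Z/p)$ vanishes on some subgroup of finite index. The next lemma uses the splitting by which Hermiller--\v Suni\'c \cite{HS} show that right-angled Artin groups are poly-free.

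\begin{lemma}\label{braid}
Let $Q$ be a compact connected manifold whose fundamental group is a virtual retract of a right-angled Artin group $A$. Every finite cover of $Q$ is covered by a finite cover $Q'$ for which there is an embedding $Q'\times D^2\to\operatorname{int}(Q\times D^2)$ homotopic to the covering map.
\begin{proof}
Call a subgroup \emph{elementary} if it is the preimage of a finite index subgroup under a homomorphism to a free group. The monodromy of the corresponding cover lifts to a braid group. The cover is therefore given by a map to a configuration space of the disk, and this yields the embedding. Elementary subgroups restrict to elementary subgroups, and every finite index subgroup of $\pi_1Q$ is the intersection of $\pi_1Q$ with one of $A$. So it suffices to show that each normal subgroup $H\leq A$ of finite index contains the end of a finite chain of successive elementary subgroups.

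We induct on the number of generators. Deleting one generator exhibits $A$ as an HNN extension of a smaller right-angled Artin group $A'$, with a retraction $A\to A'$. Take a chain from $A'$ to some $H'\leq H\cap A'$, and pull it back to a chain from $A$ to a subgroup $G$. The group $G$ is transitive on the vertices of the Bass--Serre tree, with stabilizer $H'$. Hence its quotient by the normal closure of $H'$ is free. Since $H\cap G$ contains this normal closure, it is elementary in $G$.
\end{proof}
\end{lemma}

\begin{lemma}\label{embed}
Suppose in addition that $Q^m$ is aspherical and stably parallelizable, with $\del Q\neq\emptyset$. Then $Q'\times D^2$ embeds in $\R^n$ for some finite cover $Q'$.
\begin{proof}
By Lemma \ref{braid} there is a cofinal tower of covers $Q_i$ of $Q_0=Q$ such that the manifolds $U_i=Q_i\times D^2$ are nested, $U_0\supset U_1\supset\cdots$. By goodness and the Bockstein sequence, $\varinjlim H^p(U_i;\Z)$ is a rational vector space for $p>0$.

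Write $U_0=V\times[0,1]$ with $V=Q\times[0,1]$. Let $C_0$ be the mapping cylinder of the map $\del U_0\to V/\del V$ which collapses everything outside $V\times\{1\}$. Then $E=U_0\cup C_0$ is contractible. Put $C_i=E\setminus\operatorname{int}U_i$, and let $C=\varinjlim C_i$. Since $U_i$ has a spine of codimension three, $C_i$ is simply connected. By excision and duality, $\tilde H_p(C_i)\cong H^{n-1-p}(U_i)$, compatibly with the inclusions. Thus $\tilde H_p(C)$ is a rational vector space for $p<n-1$, is $\Z$ for $p=n-1$, and vanishes for larger $p$.

We claim that the generator $[\del U_i]$ of $H_{n-1}(C)$ is spherical. A nonzero multiple of it is spherical, because $V/\del V$ is a suspension. By the homology decomposition \cite[Theorem 4H.3]{Ha}, $C\simeq C'\cup e^{n-1}$, where $C'$ is simply connected and its reduced homology groups are rational vector spaces. Then so are its homotopy groups \cite[Theorem 9.3]{FHT}. A nonzero multiple of the attaching map vanishes in $\pi_{n-2}(C')$, so the attaching map vanishes. This proves the claim, and by compactness the class is represented by a map $S^{n-1}\to C_i$ for large $i$.

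Fix a stable framing of $U_0$. The maps $\del U_i\to C$ are all framed bordant. By the Atiyah--Hirzebruch spectral sequence, $\Omega^{\rm fr}_{n-1}(C)\cong\Omega^{\rm fr}_{n-1}\oplus H_{n-1}(C)$. Both $\del U_i$ and $S^{n-1}$ are framed boundaries, and they are homologous in $C$. So for large $i$ there is a framed manifold $W\to C_i$ with boundary $\del U_i\sqcup S^{n-1}$.

The pairs $(E,S^{n-1})$ and $(U_i,\del U_i)$ satisfy Poincar\'e duality, hence so does $(C_i,\del U_i\sqcup S^{n-1})$ by the five lemma. We therefore have a normal map of degree one to a simply connected Poincar\'e pair of dimension $n\geq5$, which is the identity on the boundary. Its surgery obstruction is zero for odd $n$. For even $n$ we cancel it by a boundary sum with a plumbing along $S^{n-1}$, which turns that boundary component into a homotopy sphere. Surgery then makes $W\to C_i$ a homotopy equivalence \cite[\S II.1]{B2}. Now $U_i\cup W$ is contractible with simply connected boundary, so its interior is diffeomorphic to $\R^n$ \cite{St}.
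\end{proof}
\end{lemma}

\noindent With this we can prove Proposition \ref{X}.
\begin{proof}
The automorphisms over $\Z[\sqrt2]$ of the form $-\sqrt2x_0^2+x_1^2+\dots+x_m^2$ give a cocompact arithmetic lattice containing the coordinate reflections $r_1,\dots,r_m$. Let $\Gamma_1$ be a torsion-free normal subgroup of finite index. Finite subgroups inject into the quotient by $\Gamma_1$. Hence the mirrors of the reflections in the coset $r_j\Gamma_1$ are disjoint, and they meet those of the other cosets orthogonally. For each $j$ color the complementary regions with two colors, and pass to a subgroup preserving all $m$ colorings. This gives a closed manifold $X_0$ with hypersurfaces as required.

After a further finite cover, $X_0$ is stably parallelizable \cite{Su} and $\pi_1X_0$ is compact special \cite[Theorem 1.10]{BHW}. By \cite{HW} we may then assume that $\pi_1X_0$ and all its quasiconvex subgroups are virtual retracts of a right-angled Artin group. Let $Q$ be a component of the positive part of the first hypersurface that contains a common point. It has totally geodesic boundary, so Lemma \ref{embed} applies. Let $X$ be the double of the resulting cover $Q'$. Take $X_1=\del Q'$, and lift and double the other hypersurfaces. Since $X\cong\del(Q'\times[0,1])$, a collar embeds $X\times[0,1]$ in $Q'\times[0,1]$. Hence $X\times D^2$ embeds in $Q'\times D^2$.
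\end{proof}

Let $P$ be the hyperbolic metric of $X$, and let $s_j$ be the hyperbolic sine of the signed distance to $X_j$. Where these functions are small, they are smooth and satisfy
\begin{equation}\label{s}
\nabla^2s_j=s_jP,\qquad\langle ds_i,ds_j\rangle=\delta_{ij}+s_is_j.
\end{equation}

\section{Construction of the Model Metric}

The next proposition is the main step. What matters is that $R_0$ does not depend on $\Lambda$.

\begin{prop}\label{model}
There is a constant $R_0$ with the following property. For all large $D$ and $\Lambda$ there is an admissible metric $G$ on $X\times\R_t\times\R_\theta$, even and periodic in $\theta$, with $\sec<\frac13$, such that:
\begin{enumerate}
\item[(a)] $G=dt^2+e^{2t}(d\theta^2+g^*)$ for $t\leq-D-1$, where $g^*$ is a metric on $X$ with $\N>0$;
\item[(b)] $G=dt^2+e^{2t}(d\theta^2+\Lambda^2|d\eta|^2)$ for $-D\leq t\leq-3$ on a coordinate cube $\{|\eta_j|\leq\frac12\}\subset X$;
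\item[(c)] $G=dr^2+e^{2r}(d\theta^2+P)$ for $r\geq R_0$, where $r-t$ is constant.
\end{enumerate}
\end{prop}

The metric is obtained by inserting a cube at each common point of the $X_j$. The side lengths of the cube vary over a surface $\cS$, and the rest of $X$ is kept very small. The construction depends on a large integer $N$. Constants $c,C>0$ are independent of $N$, and $o(1)$ refers to $N\to\infty$. We begin with the side lengths.

\begin{lemma}\label{warp}
Let $\nu_0>0$ be small. There are $0<t_1<t_2<t_3$, a metric $g_{\cS}=dt^2+v(t)^2d\theta^2$ on $\cS=(-\infty,t_3]\times\R$, a scale $T(t)\geq c$, and positive functions $f_1,\dots,f_m$ on $\cS$, even and periodic in $\theta$, with the properties below. Put
\[
f_0=c_0(f_1\cdots f_m)^{1/m},\qquad\hat g=T^{-2}g_{\cS},\qquad d\tau=dt/T,\qquad\varepsilon=f_0/T,
\]
where the constant $c_0$ is so small that $f_0\leq f_l$ for all $l$.
\begin{enumerate}
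\item The curvature of $\hat g$, the ratios $f_l/f_0$, and the forms $d\log f_l$, $d\log T$, $d\tau$ are bounded with all derivatives with respect to $\hat g$. Also $\varepsilon\leq C$, $Tv'/v\geq c/N$, and $\tau(t_3)-\tau(0)\leq CN$. The functions $v,v'$ are bounded by a constant depending only on $m$ and $\nu_0$.
\item For $t\leq t_1$ the $f_l$ coincide, and they and $v$ are increasing strictly convex functions of $t$. For $t\leq0$ we have $f_l=\Lambda e^t$, $v=e^t$ and $T=1$.
\item On $[t_1,t_2]$ the $f_l$ depend only on $t$. Put $a_l=f_l'/f_l$. At each time there is an index $i$ such that the $a_l$ with $l\neq0,i$ have a common value $a\geq a_i$, comparable to $1/T$. For these $l$ and some $\sigma\in[c_ma^2,\frac1{10}]$, where $c_m>0$ depends only on $m$,
\[
\frac{f_l''}{f_l}\geq\sigma,\quad\frac{f_i''}{f_i}\geq-\sigma,\quad a_ia\geq\sigma,\quad\frac{v'}v\leq\nu_0a,\quad\frac{v''}{v'}\geq-\frac32a_0.
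\]
\item On $[t_2,t_3]$ the scale $T$ is constant, $cN^5\leq T\leq N^C$, and $\varepsilon\leq CN^{-5}$. For a constant $C_2\geq1$, the curvature of $\hat g$ is at most $C_2$ and $\nabla^2f_l\geq-C_2f_l\hat g$ for $1\leq l\leq m$. At each point, all but at most two of these $l$ satisfy $\nabla^2f_l\geq10C_2f_l\hat g$. On the first half unit and the last unit of $\tau$, all of them do, the $f_l$ are proportional functions of $t$, and $g_{\cS}$ is flat. On the last unit, $f_0\leq N^Ce^{-N}$.
\end{enumerate}
\begin{proof}
Second derivatives need only be bounded below, so we may let first derivatives jump upward and then round the corners.

\emph{The middle interval.} Let $p=1/(2m)$, and suppose all the $a_l$ agree at some time. Fix $i$. Continue $f_i$ in a $C^1$ manner by a multiple of $(t-t_0)^p$, and continue the other $f_l$ by multiples of $(t-t_0)^{1+p}$. Stop when $t-t_0$ has been multiplied by a large number $b$, and raise $a_i$ to the common value of the others. The first three inequalities of (3) hold with $\sigma=p/(t-t_0)^2$. At the corners we keep all the functions strictly convex, and they hold there with a comparable $\sigma$.

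Doing this for $i=1,\dots,m$ in turn is one \emph{cycle}. Up to the rounding, a cycle multiplies each $f_l$ by $b^{m-1/2}$ and multiplies $1/a$ by $(bp/(1+p))^m$. So if cycles are repeated, $1/a$ is comparable to $f_0^q$, where $1<q<\frac54$ for large $b$. Let $T$ be the multiple of $f_0^q$ with $T=1/a$ at $t_1$. Then $\varepsilon$ decays geometrically. We stop as soon as $\varepsilon\leq N^{-5}$, which takes $O(\log N)$ cycles. Define $v$ by
\[
T\frac{v'}v=c\,\nu_0\Big(1+\tfrac1{10}\log\frac{f_0}{f_0(t_1)}\Big)^{-2}
\]
with $c$ small. Then $v''/v'\geq-(q+\frac15)a_0$. The right side is integrable in $\tau$, so $v$ stays bounded.

\emph{The first interval.} Continue $\Lambda e^t$ and $e^t$ past $t=0$ convexly and almost linearly for a long time, and then raise the slope of the $f_l$. In this way we reach a time $t_1$ at which $a$ is as small as we wish and $v'/(va)$ has the required value.

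\emph{The last interval.} Here we normalize $\tau\in[0,N+2]$ and put $\vartheta=v(t_2)\theta/T$. We take $\hat g=d\tau^2+w(\tau)^2d\vartheta^2$ with $w(0)=1$. The derivative $w'$ equals a small constant $\nu_1$ on $[0,3]$ and on $[N-1,N+2]$, and equals $\nu_1/N$ on $[4,N-2]$. So $\hat g$ is $C^1$-close to the Euclidean metric.

Put $d_l=l/(2m+2)$. The $l$-th \emph{grid} consists of the lines $\tau\in d_l+\{1,\dots,N\}$, together with the segments $\vartheta\in\Z\pm d_l$ between the first and last of them. The $l$-th \emph{street} is the $1/(6m+6)$-neighborhood of this grid. No point lies in more than two streets.

The grid cuts the domain into rectangles, an initial strip and a final strip. On each rectangle choose a strictly convex function $\varphi$ which is negative off the street and exceeds $1$ on the boundary. A sum of two hyperbolic cosines, minus a constant, will do. On the initial strip take $\varphi$ affine in $e^\tau$; it is strictly convex because $w'=\nu_1$ there. Put $\varphi_0=\varphi$ on the rectangles and $\varphi_0=e^\tau$ on the initial strip. Let $\zeta(z)$ be nondecreasing, equal to $0$ for $z\leq0$, to $e^{-1/z}$ for small $z>0$, and to $1$ for $z\geq1$. On these pieces set
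\[
f_l=e^{-\tau}\big(\zeta(\varphi)+\epsilon\,\chi\,e^{A\varphi_0}\big),
\]
where the cutoff $\chi$ equals $1$ on $\{\varphi\leq1\}$ and vanishes near the grid. On the final strip set $f_l=\exp(A\zeta_1(\tau)-\tau)$, where $\zeta_1$ is convex, vanishes near the grid, and has slope $1$ beyond the street.

Since $\zeta'^2\leq2\zeta\zeta''$ near $0$, we have $\nabla^2(e^{-\tau}\zeta(\varphi))\geq-Ce^{-\tau}\zeta(\varphi)\hat g$. Where $\chi=1$, the Hessian of the second term is at least $(cA-C)\hat g$ times that term. Where $\chi<1$, the second term is negligible once $\epsilon$ is small in terms of $A$. Hence $\nabla^2f_l\geq-C_2f_l\hat g$ everywhere, with $C_2$ independent of $A$, and $\nabla^2f_l\geq cAf_l\hat g$ off the $l$-th street. The same bounds are immediate on the final strip. Take $A$ large.

Near $\tau=0$ the $f_l$ coincide. Multiply them by a constant and choose $T$ so that their $1$-jets match at $t_2$. The value $v'/(va)=\nu_1/(A-1)\leq\nu_0$ is reached by raising $v'$. The new scale is comparable to the old one, and we interpolate between them. Finally $f_0(t_2)\leq N^C$ and $f_0\leq Ce^{-\tau}f_0(t_2)$.
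\end{proof}
\end{lemma}

In the metric $g_{\cS}+\sum f_l^2d\xi_l^2$, a plane spanned by a growing and a shrinking direction has positive curvature. We correct this by making the cube slightly hyperbolic, while keeping its faces totally geodesic. Let $\kappa=N^{-9}$, and write the metric of curvature $-\kappa$ on $\R^m$ as
\[
g_\kappa=|d\xi|^2-\frac{\kappa(\xi\cdot d\xi)^2}{1+\kappa|\xi|^2}.
\]
Put $\eta_j=\xi_j(1+\kappa|\xi|^2)^{-1/2}$ and $K=\{|\eta_j|\leq1\}$. The faces of $K$ are totally geodesic, and the reflection in a face $\eta_j=\pm1$ preserves $\xi_l$ for $l\neq j$.

Fix a small $\delta>0$. Let $\chi$ be even and nonincreasing in $|\xi|$, equal to $1$ for $|\xi|\leq1-2\delta$ and to $0$ for $|\xi|\geq1-\delta$. Let $\psi$ be odd, with $\psi=\xi-1$ for $\xi\geq1-2\delta$, $|\psi|\leq C\delta$ and $-C\delta\leq\psi'\leq1$. Set
\[
H_l=f_0+(f_l-f_0)\chi(\xi_l),\qquad\Psi_l=2f_0\int_1^{\xi_l}H_l\psi .
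\]
Thus $\Psi_l=f_0^2(1-|\xi_l|)^2$ for $|\xi_l|\geq1-\delta$. Let $\chi_1$ be an even cutoff supported in $|\xi|>1-\delta$ and equal to $1$ near $\pm1$. For $J\subset\{1,\dots,m\}$ let $\chi_J=\prod_{j\in J}\chi_1(\xi_j)\prod_{l\notin J}(1-\chi_1(\xi_l))$. On its support let $d_J$ be the $g_\kappa$-distance to the intersection of the nearby face hyperplanes with indices in $J$. On $B=\cS\times K$ we define
\begin{gather*}
g_B=g_{\cS}+\Psi\,\mathcal C+g_K,\qquad g_K=f_0^2g_\kappa+\sum_l(H_l^2-f_0^2)\,d\xi_l^2,\\
\Psi=\sum_J\chi_J\Big(f_0^2d_J^2+\sum_{l\notin J}\Psi_l\Big),\qquad\mathcal C=C_1T^{-2}(\beta_1dt^2+\beta_2v^2d\theta^2).
\end{gather*}
The cutoff $\beta_1(t)$ rises from $0$ to $1$ in $(0,t_1)$, and $\beta_2(t)$ does so in the first half unit of $\tau$ after $t_2$. Both return to $0$ in the first half of the last unit. Near each face, $g_B$ is invariant under the reflection in that face. So the faces of $B$ are totally geodesic.

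\begin{lemma}\label{cell}
Fix $\nu_0$ small in terms of $m$, then $C_1$ large, then $\delta$ small. For large $N$ the following hold.
\begin{enumerate}
\item $\N_B-N^{-2}T^{-2}I$ is admissible and $\sec_B\leq\min(CT^{-2},\frac14)$. For $t\leq0$ we have $\N_B\geq cI$. The fibers $(K,g_K)$ have $\N>0$.
\item $|d\eta_j|$ is comparable to $f_0^{-1}$, and $\langle d\eta_i,d\eta_j\rangle=O(\kappa)f_0^{-2}$ for $i\neq j$.
\item $\nabla^2\eta_j=-h_j\,d\eta_j^2-2\alpha_j\odot d\eta_j-\Gamma_j$. Here $h_j$ is bounded, vanishes for $|\eta_j|\leq\frac12$, and has $\eta_jh_j\leq0$. Also
\[
\alpha_j^2\leq C(\hat g+\kappa|d\eta|^2),\qquad|\Gamma_j|\leq C(1-|\eta_j|)(\hat g+\kappa|d\eta|^2),
\]
and for $t\leq0$ the term $\hat g$ may be omitted from the last bound.
\end{enumerate}
\begin{proof}
We work at a point and scale so that $T=1$ there. The metric has the form $\mathsf a+g_K$, where $\mathsf a=g_{\cS}+\Psi\mathcal C$. Use Greek indices for $\cS$ and Latin indices for $K$. The components with four indices of one kind are given by the Gauss equation, and those with three by the Codazzi equation. The remaining ones are
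\[
\N_{\alpha i\beta j}=\tfrac12\nabla^2_{\alpha\beta}(g_K)_{ij}+\tfrac12\nabla^2_{ij}\mathsf a_{\alpha\beta}+\text{terms quadratic in }\del_\alpha g_K\text{ or in }\del_i\mathsf a,
\]
together with those determined from them by the Bianchi identity.

First take $\kappa=0$, and call the resulting form $\N^0$. Then $g_K=\sum H_l^2d\xi_l^2$ is flat and $\Psi=\sum\Psi_l$. Let $e_l=H_l^{-1}\del_{\xi_l}$. In an orthonormal frame, $\Psi$ and $e_l\Psi$ are $O(\delta)$ together with their base derivatives, and $\frac12e_le_l\Psi=f_0\psi'/H_l$. Hence up to $O(\delta)$ the form $\N^0$ is block diagonal. Its blocks are $\N_{\cS}$ on $\Lambda^2T\cS$, and
\begin{equation}\label{blocks}
\frac{\nabla^2H_l+f_0\psi'\mathcal C}{H_l}\ \text{ on }T\cS\wedge e_l,\qquad\frac{\langle dH_i,dH_j\rangle}{H_iH_j}\ \text{ on }e_i\wedge e_j,
\end{equation}
where the derivatives are taken along $\cS$. Wherever $H_l\neq f_l$ we have $\psi'=1$. So for large $C_1$ the first block obeys, up to $O(\delta)$, the lower bounds for $\nabla^2f_l/f_l$ given in Lemma \ref{warp}. On $[t_1,t_2]$ this refers to the $t$-direction only. Where the cutoffs $\beta_i$ vary, the $f_l$ are proportional and the term $\mathcal C$ is not needed.

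For $t\leq t_1$ this gives $\N^0\geq cI$. On $[t_1,t_2]$ the metric is a warped product with fiber $\R_\theta$ and warping function $v$. The rates $\tilde a_l=H_l'/H_l$ lie between $a_l$ and $a_0$, and $a_0\geq\max(a_i,\frac23a)$. So on $\Lambda^2\del_\theta^\perp$, up to $O(\delta)$, one eigenvalue is at least $-\sigma$ and all others are at least $\frac23\sigma$. Any three therefore have sum at least $\sigma/4$. On $\del_\theta^\perp$ we also have
\[
\nabla^2v/v'\geq\operatorname{diag}(-\tfrac32a_0,\tilde a_1,\dots,\tilde a_m)-O(\delta),
\]
and the trace of the right side on any $4$-plane is at least $a_0/3$. Let $e_0$ make the angle $\omega$ with $\del_\theta^\perp$. By the eigenvalue computation in Lemma \ref{alg}, with $\beta=0$,
\[
\sum_{i=1}^4\N^0(e_0\wedge e_i)\geq\frac\sigma4\cos^2\omega+\frac{v'}v\Big(\frac{a_0}3-C_ma|\cos\omega|\Big).
\]
For small $\nu_0$ this is at least $ca\,v'/v\geq c/N$.

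Now restore $\kappa$, with $\delta$ fixed. The fiber is the spacelike graph of $y=f_0\kappa^{-1/2}(1+\kappa|\xi|^2)^{1/2}$ over the flat metric $\sum H_l^2d\xi_l^2$. In that flat metric,
\[
\nabla^2y=f_0\sqrt\kappa\Big(\sum_l(1-\xi_l\,\del_{\xi_l}\log H_l)\,d\xi_l^2+O(\kappa)\Big)\geq\tfrac12f_0\sqrt\kappa\,|d\xi|^2 .
\]
So the fiber has $\N\geq c\kappa\varepsilon^{-2}I$. The tensors $f_0^{-2}g_K$ and $f_0^{-2}\Psi$ change by $O(\kappa)$ with all derivatives. Hence the components of curvature with exactly three fiber indices change by $O(\kappa/\varepsilon)$. Apart from the intrinsic curvature of the fiber, all other components change by $O(\kappa)$. By Cauchy--Schwarz,
\[
\N_B\geq\N^0+c\kappa\varepsilon^{-2}\,g_K\wedge g_K-C\kappa I .
\]
This proves admissibility, with the stated margin, for $t\leq t_2$. On $[t_2,t_3]$ we have $\kappa\varepsilon^{-2}\geq cN$. Let $V$ be spanned by $T\cS$ and the at most two exceptional $e_l$. By \eqref{blocks}, $\N_B\geq(-2C_2I)\oplus9C_2I$ on $\Lambda^2V\oplus(\Lambda^2V)^\perp$. Since $\dim V\leq4$, Lemma \ref{alg} applies. The bounds on $\sec_B$ follow from the same formulas, using $\sigma\leq\frac1{10}$ on the middle interval and $T\to\infty$ on the last.

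Statement (2) is clear. For (3), the Christoffel symbols with an upper fiber index, in the coordinates $\eta$ on $K$, are bounded with all derivatives. For $\kappa=0$ we get $h_j=\del_{\xi_j}\log H_j$, the form $\alpha_j$ is the base differential of $\log H_j$, and $\Gamma_j$ has only base components. These last vanish where $\mathcal C=0$. Restoring $\kappa$ changes the symbols by $O(\kappa)$. We keep the same $h_j$ and put all other terms containing $d\eta_j$ into $\alpha_j$. Then $\Gamma_j$ vanishes on the totally geodesic faces $\eta_j=\pm1$, which gives the factor $1-|\eta_j|$. For $t\leq0$ the metric is a warped product over $\cS$, so $\Gamma_j$ has only fiber components.
\end{proof}
\end{lemma}

We now insert the cubes into $X$. Let $\mu(t)$ be nondecreasing, equal to $1$ for $t\leq-2$ and to $N^2$ for $t\geq-1$. Define $\lambda(t)$ by $d\log\lambda=\mu\,d\tau$ and $\lambda(t_3)=e^{-N/2}$. Then
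\begin{equation}\label{lam}
\lambda\leq e^{-N/2},\qquad\lambda/f_0\geq e^{-CN^3}.
\end{equation}
Let $\Theta=N^4$, and fix a small constant $s_0$. Let $u$ be the odd function with $u=\pm1$ for $\pm s\geq s_0$ whose derivative is a constant times $e^{-\Theta s^2/2}$, multiplied by a fixed cutoff equal to $1$ on $|s|\leq s_0/2$. Since $X_j$ separates, $u(s_j)$ extends smoothly to $X$ by the values $\pm1$. Put
\[
\Sigma=\{\eta_j=u(s_j),\ 1\leq j\leq m\}\subset(B\times X,\ g_B+\lambda^2P).
\]
This is a graph over $\cS\times X$.

\begin{lemma}\label{graph}
If $s_0$ is small and $N$ is large, the induced metric on $\Sigma$ is admissible and has $\sec<0.3$.
\begin{proof}
All inequalities are between forms on $T\Sigma$. There $d\eta_j=u_j'\,ds_j$, where $u_j'=u'(s_j)$, so $|d\eta|^2\leq C\Theta P$. Set
\[
\cQ=\tfrac12\mu^2d\tau^2+c\sqrt\mu\,T^{-2}g_B,\qquad\cW=P+\cQ .
\]
We first claim that
\begin{equation}\label{hess}
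\nabla^2\lambda/\lambda\geq\cQ-o(1)P .
\end{equation}
For $t\leq-1$ this follows from $\nabla^2t=g_B-dt^2$. For $t\geq-1$ the left side is $N^4d\tau^2+N^2\nabla^2\tau$. In units with $T=1$, the form $\nabla^2\tau$ is bounded, and it is block diagonal on $\ker dt$. It is at least $c/N$ in the $\theta$-direction. On the fiber it is at least $cg_K$ for $t\leq t_2$, and at least $-Cg_K$ for $t\geq t_2$. In the latter range $N^2g_K\leq CN^2\varepsilon^2\Theta P=o(1)P$. The terms involving $d\tau$ are absorbed by Cauchy--Schwarz, and \eqref{hess} follows.

Let $Q_j$ be the ambient Hessian of $u(s_j)-\eta_j$, and let $\mathcal G_{ij}$ be the Gram matrix of the differentials of these functions. By the warped product formulas and the Gauss equation,
\begin{equation}\label{gauss}
\N_\Sigma\geq\N_B+2\lambda\nabla^2\lambda\wedge P+\lambda^2P\wedge P-\sum\mathcal G^{ij}Q_i\wedge Q_j,
\end{equation}
where by \eqref{s}
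\[
\mathcal G_{ij}=\langle d\eta_i,d\eta_j\rangle+\lambda^{-2}u_i'u_j'(\delta_{ij}+s_is_j).
\]
Call $j$ \emph{active} if $|s_j|\leq s_0/2$. For such $j$, \eqref{s} and Lemma \ref{cell}(3) give $Q_j=u_j'(s_jP-F_j)$, where
\[
F_j=\Theta_js_j\,ds_j^2+2b_j\odot ds_j-\Gamma_j/u_j',\qquad b_j=d\log\lambda-\alpha_j,
\]
and $\Theta_js_j=\Theta s_j-u_j'h_j$. The properties of $h_j$ give $\Theta\leq\Theta_j\leq C\Theta$. Put $k_j=\sqrt\Theta(1+\sqrt\Theta|s_j|)$. The Gaussian tail bound gives $1-|u|\leq Cu'/k_j$ at $s_j$, so
\begin{equation}\label{est}
b_j^2\leq C\cW,\qquad|\Gamma_j/u_j'|\leq o(1)\,\cW/k_j .
\end{equation}

If $j$ is not active, then $u'$, $|u''|$ and $1-|u|$ are at most $e^{-cN^4}$ at $s_j$. By \eqref{lam}, $\mathcal G_{jj}^{-1/2}|Q_j|\leq e^{-cN^4}\lambda\cW$. For active $j$ the same quantity is at most $C\Theta\lambda\cW$. After normalization by its diagonal, $\mathcal G$ is close to the identity. So in \eqref{gauss} we may discard the inactive indices and the terms $\langle d\eta_i,d\eta_j\rangle$ with $i\neq j$. The error is $O(\kappa\Theta^2)\lambda^2\cW\wedge\cW=o(1)\lambda^2\cW\wedge\cW$.

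The remaining matrix is diagonal plus rank one. With
\[
E_j=\big(1+\lambda^2|d\eta_j|^2/u_j'^2\big)^{-1}\in(0,1],\qquad d=\sum E_js_j^2,\qquad F=\sum E_js_jF_j,
\]
its inverse is given by $\lambda^{-2}u_i'u_j'\mathcal G^{ij}=E_i\delta_{ij}-E_iE_js_is_j/(1+d)$. Expanding, we obtain the identity
\begin{equation}\label{id}
P\wedge P-\lambda^{-2}\sum\mathcal G^{ij}Q_i\wedge Q_j=\frac{(P+F)\wedge(P+F)}{1+d}-\sum E_jF_j\wedge F_j .
\end{equation}
The first two terms of $F_j$ together have the form $a\odot ds_j$, whose wedge square is nonpositive. They are also bounded by $Ck_j\cW$. So \eqref{est} gives $F_j\wedge F_j\leq o(1)\cW\wedge\cW$. Next,
\[
|2s_jb_j\odot ds_j|\leq\Theta s_j^2\,ds_j^2+b_j^2/\Theta .
\]
Hence $F=F_+-C\Theta^{-1}\cW$ with $0\leq F_+\leq Cs_0^2\Theta\,\cW$, and therefore
\[
(P+F)\wedge(P+F)\geq P\wedge P-2C\Theta^{-1}\cW\wedge(P+F_+).
\]
Since $d\leq ms_0^2$, the right side of \eqref{id} is at least $P\wedge P-(Cs_0^2+o(1))\cW\wedge\cW$. The constant $C$ here does not depend on $s_0$.

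For small $s_0$, \eqref{hess} and \eqref{gauss} now give
\[
\N_\Sigma\geq\N_B-\lambda^2\cQ\wedge\cQ+\tfrac12\lambda^2(2\cQ\wedge P+P\wedge P).
\]
By \eqref{lam}, $\lambda^2\cQ\wedge\cQ\leq N^{-2}T^{-2}g_B\wedge g_B$. So $\N_\Sigma$ dominates the restriction to $T\Sigma$ of
\[
(\N_B-N^{-2}T^{-2}I)\oplus c\sqrt\mu\,T^{-2}I
\]
on $\Lambda^2TB\oplus(\Lambda^2TB)^\perp$. The conclusion follows from Lemmas \ref{cell}(1) and \ref{alg}.
\end{proof}
\end{lemma}

\noindent It remains to adjust the two ends in order to prove Proposition \ref{model}.
\begin{proof}
For $t\leq-2$ the metric of $\Sigma$ has the form (a). The computation of Lemma \ref{graph} with $\cS$ replaced by a point and $\cQ=0$ shows that $g^*$ has $\N>0$. Near a common point of the $X_j$ the functions $\eta_j=u(s_j)$ are coordinates on $\{|\eta_j|\leq\frac34\}$, and there $g^*\to\Lambda^2|d\eta|^2$ smoothly as $N\to\infty$. Cutting off the difference for $-D-1\leq t\leq-2$ gives (b). The curvature stays close to $-1$ in this region.

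On the last $\tau$-interval of length $N^{-2}$, the metric is $g_{\cS}+\lambda^2(P+\lambda^{-2}g_K)$. The term $\lambda^{-2}g_K$ is $O(N^Ce^{-N})$ in $C^2$, and we cut it off. The flat base plane is unaffected, and $\N$ stays positive on its orthogonal complement. So the metric remains admissible, with $\N\geq0$. At $t_3$ it is $dt^2+v^2d\theta^2+\lambda^2P$, where $\lambda,\lambda'\leq1$ and $v,v'$ are bounded in terms of $m$ alone. Join both $v$ and $\lambda$ convexly, over an interval of length $2$, to $e^r$ at $r=R_0$. This is possible with $R_0$ depending only on $m$, and it gives (c).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{bdry}}

Throughout this section $n\geq5$, and we assume $(\star_j)$ for $j<n$. We fix $X$ and an embedding $X\times D^2\subset S^n$. A constant is \emph{universal} if it depends only on these data.

\begin{lemma}\label{surg}
There is a universal $\rho_0$ with the following property. Suppose an admissible $n$-manifold contains the tube
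\[
d\rho^2+\sinh^2\!\rho\,d\omega^2+\cosh^2\!\rho\,dz^2,\qquad\rho\leq\rho_0+1,\quad z\in\R/\ell\Z,\quad\ell\geq1 .
\]
Then surgery on its core gives an admissible manifold, with the metric unchanged for $\rho\geq\rho_0$.
\begin{proof}
Proposition \ref{ext} gives an admissible metric on $S^{n-2}\times D^2$ which ends in a funnel over the product of the unit sphere and a circle of length one. For large $\rho_0$, its two warping functions can be joined convexly, over an interval of length $2$, to $\sinh\rho$ and $\ell\cosh\rho$ at $\rho_0$. Their slopes exceed $1$, so $\N>0$ on the joining region.
\end{proof}
\end{lemma}

Next we turn the model into a conformally compact metric. Let $\theta_-=\min(\theta,0)$, and consider the following region of the upper half-space:
\begin{gather*}
\mathcal H=\Big\{x>0,\ |\eta_j|\leq\tfrac13,\ \theta\leq\tfrac L2,\ e^4\leq\sqrt{x^2+\theta_-^2}\leq e^{D-1}\Big\},\\
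\text{with metric}\quad x^{-2}(dx^2+d\theta^2+\Lambda^2|d\eta|^2).
\end{gather*}
Its part with $\theta<-e^4$ reaches the boundary at infinity.

\begin{lemma}\label{W}
Given large $D$ and $\Lambda$, for arbitrarily large $L$ the interior of $W=X\times D^2$ has an admissible metric with the following properties. It contains $\mathcal H$, and it is a funnel $\F(\gamma)$ beyond a universal value of $r$. The vertical lines of $\mathcal H$ that reach $x=0$ become lines of the funnel, and $\gamma$ is flat there. Moreover $\gamma$ extends to a metric on $S^n\setminus\operatorname{int}W$ with a product collar, with universal bounds on injectivity radius, curvature and ten derivatives, and with volume at most $C_0L+C'$. Here $C_0$ is universal and $C'$ is independent of $L$.
\begin{proof}
Take $G$ from Proposition \ref{model}, and let $L$ be a large multiple of its period. On $[-D-3,-D-1]$ replace $G$ by $dt^2+v^2d\theta^2+f^2g^*$. Here $v$ is convex and starts as $\frac\pi L(t+D+3)$, while $f$ is strictly convex and even about $t=-D-3$. Then $t$ and $\theta\in\R/2L\Z$ are polar coordinates on a plane. The modified part has $\N\geq0$, with $\N>0$ on the complement of the base plane, so it is admissible.

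Keep the half $0\leq\theta\leq L$. Its boundary $Y\cong X\times\R$ is totally geodesic, and $g_Y$ does not depend on $L$. Attach $Y\times[0,\infty)$ with the metric $d\rho^2+\cosh^2\!\rho\,g_Y$, which is admissible by \eqref{cosh}. This metric agrees with the continuation of $G$ to first order along $Y$. It agrees with it exactly, for small $\rho$, over the ends of $Y$ and over the interior of the hyperbolic region (b). Interpolate between the two by a cutoff which varies slowly in $\log\rho$ and is supported near $\rho=0$, as in \cite{BH}. The curvature of the result is arbitrarily close to a convex combination of the two curvatures, so it is admissible. With $x=e^{-t}$, the region (b) and its continuation contain $\mathcal H$.

Choose a positive function $x_Y$ on $Y$ which equals $e^{-r}$ on the ends and $e^{-t}$ on the hyperbolic region. Then $x=x_Y/\cosh\rho$ on the attached half, together with $x=e^{-r}$ on the other half, is a defining function near infinity. The conformal infinity has a representative $\gamma_0$ equal to $P+d\theta^2$ on $X\times[0,L]$. The rest of it, call it $\Omega$, is independent of $L$. Cut off the error term over $\Omega$. The metric is then $\F(\gamma_0)$ for $r\geq R_0$ over $X\times[0,L]$, and for $r\geq r_1$ everywhere, with $r_1$ independent of $L$.

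To define the metric on the complement, start from a fixed metric on $S^n\setminus\operatorname{int}W$ whose boundary is the product of $X$ and a circle of length one. Attach the product of $X$ with an annulus in which the length of the circle grows exponentially to $L+1$. This has universally bounded geometry and volume at most $C_0L$. Then attach a collar which interpolates to $\gamma_0$. It differs from the product only on a compact set $\Omega'$ near $\Omega$, independent of $L$.

Let $\phi$ be a smoothing of $\max(0,\phi_1-\epsilon\dist(\cdot,\Omega'))$ which is constant near $\Omega'$. Here $\epsilon$ is small and universal, and $\phi_1$ is large, in particular larger than $r_1+1$. Multiply the metric by $e^{2\phi}$, and make it a product in a unit collar. The bounds on the geometry are now universal, and the added volume is independent of $L$. Finally put $\gamma=e^{2\phi}\gamma_0$ and $\tilde r=r-\phi$. For $\tilde r\geq R_0$ the metric on $W$ is $(d\tilde r+d\phi)^2+e^{2\tilde r}\gamma$. Since $d\phi$ and its derivatives are $O(\epsilon)$, we can cut off $d\phi$ at a universal value of $\tilde r$.
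\end{proof}
\end{lemma}

\begin{prop}\label{step}
The statement $(\star_n)$ holds.
\begin{proof}
Let $\gamma_\ell$ be the metric on the boundary of a rounded solid cylinder in $\R^n$ of radius $3$ and length $\ell$. We take the ends to be of a fixed rotationally symmetric shape, each containing a flat disk of radius $2$. Fix one of these disks and call it the \emph{tip}.

\emph{The outside.} Take $W$ from Lemma \ref{W}, and a point $p\in\del W$ in the closure of $\mathcal H$, to be specified below. In $S^n\setminus W$ there is an embedded arc which starts near $p$, passes within a universal distance of every point, and has a tubular neighborhood with universal bounds. To find it, walk around a spanning tree of a net. Each unit ball meets boundedly many strands, so they can be separated uniformly by general position. Its length satisfies
\begin{equation}\label{length}
\ell\leq C_0'L+C'',
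\end{equation}
with $C_0'$ universal and $C''$ independent of $L$. Remove a tubular neighborhood of the arc, and call what remains $Z$. After a bounded change of metric, the new boundary $Y_+$ is $\gamma_\ell$, and a column joins the $\gamma$-disk of radius $2$ about $p$ to the tip.

These manifolds $Z$ form a tame family with universal bounds. By Proposition \ref{ext} there are universal $R_1\geq\rho_0+2$ and $R_2$ such that the metric of $W\cap\{r\leq R_1\}$ extends admissibly over $Z$. The extension ends in $\F(\gamma_\ell)$ at $r=R_2$, and it is hyperbolic over the unit disk of the column.

\emph{The hole.} Consider a box in $\R^{n-1}$ whose sides are longer than a universal constant. It contains a zigzag arc with a uniform tubular neighborhood, of any length up to a universal multiple of its volume. Place the arc in the middle of $\R^{n-1}\times[0,1]$ and remove a tubular neighborhood of it. Let $Y_-$ consist of $\R^{n-1}\times\{0\}$ and the new boundary, and let $Y_+=\R^{n-1}\times\{1\}$. After a bounded change of metric the new boundary is $\gamma_\ell$, and a column joins its tip to $Y_+$. The region outside the box is also a column. Replacing $\R^{n-1}$ by a large torus, we again have a tame family.

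We may assume $R_2$ is large enough for this family. Proposition \ref{ext} then gives a universal $R_3$ and an admissible modification of the hyperbolic slab $\R^{n-1}\times[R_2,R_3]$. The modification is supported over the box. It removes a ball, and the new boundary is the \emph{inner} boundary $r=R_2$ of $\F(\gamma_\ell)$.

We place this slab in $\mathcal H$ with $r=R_3$ at height $x=e^5$, which rescales the horizontal coordinates by a universal factor. For $D$ and $\Lambda$ large, $\mathcal H$ has room for a box of volume $c\Lambda^mL$ with $c$ universal. We let the box extend a universal distance into $\theta<0$, so that the column from the tip lies over $\theta<-e^4$. The vertical line through its center then continues to a point of $\del W$, which we take as $p$. Given $R$, choose $D$ and then $\Lambda$ so large that $\mathcal H$ also contains a ball of radius $R$ above the slab, and that the box can hold an arc of length $(C_0'+1)L$. Then choose $L>C''$. By \eqref{length} we can drill the hole with the same $\ell$ as on the outside.

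\emph{Closing up.} We now have an admissible metric on $S^n$ minus two balls. One boundary is the outer boundary $r=R_2$ of $\F(\gamma_\ell)$, and the other is the inner one. Glue them, tip to tip. The vertical line runs from the hole through $\mathcal H$ toward $p$, then through the column of $Z$ and back to the hole. So it closes up to a geodesic which crosses the gluing sphere once. Along it the metric is hyperbolic on a tube of radius $\rho_0+1$, because $R_1\geq\rho_0+2$. By composing the gluing with an element of $O(n-1)$ we make the holonomy of this tube trivial. The gluing map comes from embeddings of the two balls, so the manifold is $S^1\times S^{n-1}$ and the geodesic generates its fundamental group. Lemma \ref{surg} gives an admissible metric on $S^n$, which still contains the ball of radius $R$.
\end{proof}
\end{prop}

\noindent By induction $(\star_n)$ holds in all dimensions, and the two theorems follow quickly.
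\begin{proof}
A single compact connected manifold with $Y_+\neq\emptyset$ is a tame family. So Theorem \ref{bdry} is Proposition \ref{ext} with $Y_-=\emptyset$, followed by the rest of the funnel.

For Theorem \ref{main} we may assume that $M$ is connected. If $M$ is closed, apply Theorem \ref{bdry} to the complement of a ball, with $\gamma$ round. Join the warping function $e^r$ convexly to $\sinh\rho$ at a large radius $R$. Then attach the disk $S^n\setminus B_R$ given by $(\star_n)$ with radius $R+1$.

If $M$ is open, exhaust it by compact connected domains $M_i$ whose complements have no relatively compact components. Every component of $M_{i+1}\setminus\operatorname{int}M_i$ then meets $\del M_{i+1}$. Apply Proposition \ref{ext} to these cobordisms in turn, and insert a piece of funnel of length at least one between consecutive ones. The resulting metric is complete and admissible. Averaging over frames gives $\Ric_k<0$ for all $k\geq4$.
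\end{proof}

\section{Remarks on the cases $k=2,3$}

\begin{rmk}
The number four enters through Lemma \ref{warp}(4). Where two streets cross, we have no control over the sign of the curvature on a $4$-plane, spanned by the two directions of $\cS$ and two directions of the cube. The base is two-dimensional because $X$ is embedded in codimension two, and that in turn comes from realizing covers as braids. Our method therefore does not give $\Ric_3<0$.
\end{rmk}

\noindent Since $k=1$ is obstructed, what is left of Question \ref{q} is the following.

\begin{ques}
Does every closed manifold of dimension $n\geq5$ admit a metric with $\Ric_3<0$? Does every closed manifold of dimension $n\geq4$ admit one with $\Ric_2<0$?
\end{ques}

\end{document}
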